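\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsthm}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ox}{\otimes}
\newcommand{\w}{\wedge}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\Lt}{L_{\ge2}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

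\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}


\begin{document}

\title{Free Lie algebras and syzygies of highest weight orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=G/P$ be the projective orbit of a highest weight vector, and let $L$ be the graded Lie superalgebra Koszul dual to its coordinate algebra. Gorodentsev, Khoroshkin and Rudakov identified the syzygy algebra of $X$ with $H^\bullet(\Lt,\CC)$. We prove that the even part of $L$ is a free Lie algebra. This reduces the Chevalley complex of $\Lt$ to one linear map, whose kernel and cokernel are the syzygies of odd and of even order. In particular every highest weight orbit has property $N_2$, and a syzygy of order $p$ and degree $p+q$ has $p\ge2q-1$. For tensor representations of classical groups we prove that $p\ge q(q+1)/2$, which is optimal for every $q$. This bound persists for $q\ge150$ when exceptional factors are allowed. For spinor representations we obtain $p\ge q(q+2)/3$.
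\end{abstract}

\maketitle

\section*{Introduction}

Let $X\subset\PP(V)$ be the projective orbit of the highest weight vector in an irreducible representation $V$ of a complex semisimple group $G$. Write $A$ for its coordinate algebra and $R_{p,n}$ for the space of syzygies of $A$ of order $p$ and degree $n$. The algebra $A$ is Koszul, and its dual is the enveloping algebra of a graded Lie superalgebra $L=L_1\oplus\Lt$. The main theorem of Gorodentsev, Khoroshkin and Rudakov \cite[Th.\,3.6.1, 3.6.3]{GKR} is an isomorphism of algebras $R\simeq H^\bullet(\Lt,\CC)$, under which
\begin{equation}\label{GKR}
   R_{p,p+q}\simeq H^q(\Lt,\CC)_{p+q}\;.
\end{equation}
This holds for every commutative Koszul algebra, so it makes no use of the group. It implies the bound $p\ge q$ of Backelin and Kempf for the nonzero spaces \eqref{GKR}, and in that generality the bound cannot be improved\footnote{see \cite{Ba}, \cite{Ke}, \cite{ACI}; equality is attained by complete intersections of quadrics}. Later work has extended \eqref{GKR} to other settings \cite{GGST}, \cite{CJPS}, and has recognized $L$ as the positive part of a Borcherds superalgebra \cite{CP}.

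Here we use the group to sharpen \eqref{GKR} in two ways. We replace the Chevalley complex on the right by a single linear map, and we find how far the nonzero spaces must stay from the line $p=q$.

There are four sections. In \S1 we prove that for every $X$ and every $k\ge2$ the subalgebra $\bigoplus_aL_{ka}\subset L$ is free (Theorem \ref{free}). In particular,
$$\ff=L_2\oplus L_4\oplus L_6\oplus\cdots\quad\text{\it is a free Lie algebra.}$$
Earlier freeness results concern ideals of $L$ for particular varieties\footnote{$\Lt$ for rational normal curves \cite{GKR}, and $L_{\ge3}$ for 10-dimensional pure spinors \cite{MS} and for $\Gr(2,5)$ \cite{Ce}}.

In \S2 we deduce the strengthened form of \eqref{GKR}. Let $\cP$ be the algebra of polynomials on $L_3\oplus L_5\oplus\cdots$. Then the syzygies of odd and even orders fit into an exact sequence
$$0\longrightarrow R^{\rm odd}\longrightarrow H^1(\ff,\cP)\longrightarrow\cP^{\,\ff}\longrightarrow R^{\rm ev}\longrightarrow0\;,$$
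where $\cP^{\,\ff}\to R^{\rm ev}$ is a homomorphism of algebras (Theorem \ref{main}). Counting degrees gives
\begin{equation}\label{lin}
   R_{p,p+q}\ne0\quad\Longrightarrow\quad p\ge2q-1\;.
\end{equation}
Thus every highest weight orbit has the Green--Lazarsfeld property $N_2$: all relations between its quadratic equations follow from linear ones. This is best possible, since $\Gr(2,5)$ fails $N_3$. Property $N_2$ was known for special classes, such as Segre varieties \cite{Ru} and embeddings by proper powers of ample line bundles \cite{Ma}, \cite{BCR}; we know no earlier proof in general. For Koszul algebras with property $N_2$, the estimate of Avramov, Conca and Iyengar \cite{ACI} is $q\le2\lfloor p/3\rfloor+1$, and \eqref{lin} lowers its slope from $2/3$ to $1/2$.

In \S3, which is independent of \S\S1--2, we adapt Garland's method \cite{Ga} to Koszul complexes, and compute the eigenvalues it requires for grassmannians and spinor varieties.

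In \S4 we reduce an arbitrary orbit to these cases (Theorem \ref{quad}). If $V$ is a tensor representation of a product of classical groups, then
\begin{equation}\label{sharp}
   R_{p,p+q}\ne0\quad\Longrightarrow\quad p\ge\frac{q(q+1)}2\;.
\end{equation}
Equality holds for $\Gr(2,q+3)$. So the degree bound found in \cite[Th.\,4.4.1]{GKR} by computing the syzygies of $\Gr(2,N)$ holds for this whole class, and is optimal for each $q$. It remains true with exceptional factors if $q\ge150$. If spinor representations are allowed, we get $p\ge q(q+2)/3$ in the same ranges.

We do not determine the optimal bound for all orbits at once. Inequality \eqref{sharp} fails for some spinor and exceptional varieties at small $q$, and we do not know whether it holds for spinor varieties at large $q$ (see \ref{rest}).

\section{The even part of the dual Lie superalgebra}

\subsection{Notation}
Let $G$ be connected and simply connected, with Lie algebra $\fg$, Cartan subalgebra $\fh$, simple roots $\alpha_1,\dots,\alpha_r$ and Killing form $(\,,\,)$. We write $V_\mu$ for the irreducible module of highest weight $\mu$, and put $V=V_\la$ with $\la\ne0$. Then (see \cite[1.3, 3.1]{GKR})
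$$A=\bigoplus_{t\ge0}V_{t\la}^*\;,\qquad R_{p,n}=\Tor_p^{S(V^*)}(A,\CC)_n\;,\qquad L=\Lie(V)/(V_{2\la})\;.$$
In the last formula $V$ is odd of degree $1$, and $V_{2\la}\subset S^2V$ is the space of relations.

Let $\Omega_2\in\fg\ox\fg$ be the Casimir tensor and $c_\mu=(\mu+2\varrho,\mu)$. On a component $V_\xi\subset V_\mu\ox V_\nu$ the tensor $\Omega_2$ acts as $\frac12(c_\xi-c_\mu-c_\nu)$. This number is at most $(\mu,\nu)$, with equality only for $\xi=\mu+\nu$.

\begin{lemma}\label{T}
Let $M$ and $M'$ be finite dimensional $\fg$-modules whose weights are sums of $a\ge1$ and of $b\ge1$ weights of $V$ respectively. Then the operator
$$T=ab\,(\la,\la)-\Omega_2$$
on $M\ox M'$ has nonnegative eigenvalues. They are positive if $a\la$ is not a weight of $M$ or $b\la$ is not a weight of $M'$. The kernel of $T$ on $V\ox V$ is $V_{2\la}$.
\end{lemma}

\begin{proof}
Let $V_\mu\subset M$ and $V_\nu\subset M'$. Since $\mu$ is dominant and $b\la-\nu$ is a sum of positive roots, $(\mu,\nu)\le b\,(\mu,\la)$. A weight $\mu'\ne\la$ of $V$ has $|\mu'|\le|\la|$, so $(\mu',\la)<(\la,\la)$. Hence $(\mu,\la)\le a\,(\la,\la)$, with equality only for $\mu=a\la$. The same holds with $M$ and $M'$ interchanged, and all three claims follow.
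\end{proof}

\subsection{An auxiliary Lie algebra}
We first work with an ordinary Lie algebra, and pass to $L$ at the end. Fix $E=\CC^m$, and let $\fG$ be the contragredient Lie algebra \cite[Ch.\,1]{Ka} of the real symmetric matrix $C$ of size $r+m$ with entries
$$C_{i,i'}=(\alpha_i,\alpha_{i'})\;,\qquad C_{i,r+j}=-(\alpha_i,\la)\;,\qquad C_{r+j,r+j'}=0$$
for $i,i'\le r$ and $j,j'\le m$. Denote its Chevalley generators by $e_i,f_i$ and its last $m$ simple roots by $\beta_j$. By \cite[2.2, 2.7]{Ka}, $\fG$ has a nondegenerate invariant symmetric form $(\,|\,)$, for which $C$ is the Gram matrix of the simple roots and $(e_i|f_i)=1$. It also has an antilinear anti-involution $*$ with $e_i^*=f_i$, and $\ip xy=(x|y^*)$ is a Hermitian form satisfying
\begin{equation}\label{contra}
   \ip{[z,x]}y=\ip x{[z^*,y]}\;,\qquad \ip xy=\ip{y^*}{x^*}\;.
\end{equation}
Give degree $1$ to the $f_{r+j}$, degree $-1$ to the $e_{r+j}$, and degree $0$ to the other generators. The components $\fG_a$ are mutually orthogonal, and $\ip{\,}{\,}$ is nondegenerate on each of them. Put $\fu=\bigoplus_{a\ge1}\fG_a$.

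The Serre relations for $\mathrm{ad}\,e_i$ and $\mathrm{ad}\,f_i$ with $i\le r$ hold in $\fG$, by the usual argument \cite[Lemma 1.5, \S3.3]{Ka}. So these $e_i,f_i$ generate a copy of $\fg$, and each $f_{r+j}$ generates a copy of $V$ under $\fg$. Thus $\fu$ is generated by $\fu_1=V\ox E$, where the Hermitian form is positive definite.

We have an orthogonal sum $\fG_0=\fg\oplus\mathfrak z$ with $\mathfrak z$ central. Write $-\beta_j=\la+\zeta_j$ with $\zeta_j\in\mathfrak z^*$. Since $(\beta_j|\beta_{j'})=0$, we get $(\zeta_j|\zeta_{j'})=-(\la,\la)$. Therefore \emph{the Casimir tensor of $\fG_0$ acts on $\fu_a\ox\fu_b$ as $-T$}, with $T$ as in Lemma \ref{T}.

\subsection{The Laplace operator}
The identity below is a version of Kostant's formula \cite{Ko}, and the positivity argument after it follows Kac and Peterson \cite{KP} and Borcherds \cite{Bo}. We include the proofs because we need the identity on subalgebras\footnote{for free subalgebras of Borcherds algebras compare \cite{Ju}}.

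Fix $k\ge1$ and put $\fs=\bigoplus_{a\ge1}\fu_{ka}$. Consider the Chevalley differentials $\Lambda^3\fs\xrightarrow{\partial}\Lambda^2\fs\xrightarrow{\partial}\fs$, given by
$$\partial(x\w y)=[x,y]\;,\qquad\partial(\omega\w z)=\partial\omega\w z+z\cdot\omega\quad(\omega\in\Lambda^2\fs)\;,$$
where the dot is the adjoint action. The exterior powers carry the determinant Hermitian forms, which are nondegenerate on their finite dimensional graded components. Let $\delta$ be the adjoint of $\partial$, and let $D=\partial\delta:\fs\to\fs$.

\begin{lemma}\label{lap}
On $\Lambda^2\fs$ we have $\;\delta\partial+\partial\delta=D\ox1+1\ox D+T$.
\end{lemma}

\begin{proof}
Since $\delta(x\w y)=\delta x\w y-\delta y\w x$, we have
$$\partial\delta(x\w y)=Dx\w y+x\w Dy+y\cdot\delta x-x\cdot\delta y\;.$$
So it suffices to prove that
\begin{equation}\label{cocycle}
   \delta[x,y]=x\cdot\delta y-y\cdot\delta x+T(x\w y)\;.
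\end{equation}
Take homogeneous $x,y,z,t\in\fs$ with $\deg x+\deg y=\deg z+\deg t$, and put
$$\Phi(x,y;z,t)=\ip{[z^*,y]}{[x^*,t]}=\ip y{[z,[x^*,t]]}\;.$$
The brackets $[z^*,y]$ and $[x^*,t]$ have the same degree $c$, which is divisible by $k$. Split $\Phi=\Phi_++\Phi_0+\Phi_-$ according to the sign of $c$. By \eqref{contra} and the Jacobi identity,
$$\ip{\delta[x,y]}{z\w t}=\ip y{[x^*,[z,t]]}=\Phi(x,y;z,t)-\Phi(x,y;t,z)\;.$$
We compute the contributions of the three summands.

The adjoint of $\mathrm{ad}\,x:\fs\to\fs$ sends $t$ to $[x^*,t]$ if this has positive degree, because it then lies in $\fs$, and to zero otherwise. Hence $\Phi_+$ contributes $\ip{x\cdot\delta y}{z\w t}$. The second identity in \eqref{contra} gives $\Phi_-(x,y;z,t)=\Phi_+(y,x;t,z)$, so $\Phi_-$ contributes $-\ip{y\cdot\delta x}{z\w t}$. Finally, for dual bases $g_i,g^i$ of $\fG_0$,
$$\Phi_0(x,y;z,t)=\sum_i\ip{[g_i,y]}z\ip{[g^i,x]}t=-\ip{T(x\ox y)}{t\ox z}\;.$$
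So $\Phi_0$ contributes $\ip{T(x\w y)}{z\w t}$. This proves \eqref{cocycle}.
\end{proof}

\begin{lemma}\label{pos}
The form $\ip{\,}{\,}$ is positive definite on $\fu$.
\end{lemma}

\begin{proof}
Take $k=1$ and $n\ge2$, and assume positivity in degrees less than $n$. Then the degree $n$ components of $\Lambda^2\fu$ and $\Lambda^3\fu$ are positive definite, and $D\ge0$ in degrees less than $n$. Every element of $\fu_n$ has the form $\partial\omega$. Subtracting from $\omega$ its orthogonal projection onto $\partial\Lambda^3\fu$, we may assume that $\delta\omega=0$. By Lemmas \ref{lap} and \ref{T},
$$\ip{\partial\omega}{\partial\omega}=\ip{(D\ox1+1\ox D+T)\,\omega}\omega\ge0\;.$$
A nondegenerate semidefinite form is definite.
\end{proof}

\subsection{Freeness}
Recall that the second homology of a positively graded Lie superalgebra over $\CC$ is its space of minimal relations. In particular, the superalgebra is free if and only if this homology vanishes.

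\begin{theorem}\label{free}
For every highest weight orbit and every $k\ge2$, the Lie superalgebra $\bigoplus_{a\ge1}L_{ka}$ is free.
\end{theorem}

\begin{proof}
By Lemma \ref{pos}, $H_2(\fs)$ is isomorphic to the kernel of $\delta\partial+\partial\delta$ on $\Lambda^2\fs$. Since $D\ge0$ and $T\ge0$, this kernel lies in $\ker T$.

First let $k=1$. On $\Lambda^2\fu_1$ we have $\delta\partial=T$, so the kernel of the bracket there is $V_{2\la}\ox\Lambda^2E$. Thus $2\la$ is not a weight of $\fu_2$. For $a\ge2$ the module $\fu_a$ is a quotient of $\fu_2\ox\fu_1^{\ox(a-2)}$, so $a\la$ is not one of its weights. By Lemma \ref{T}, $T$ is positive definite on $\fu_a\ox\fu_b$ unless $a=b=1$. It follows that $\fu$ has no minimal relations of degree greater than $2$, that is,
\begin{equation}\label{uE}
   \fu=\Lie(V\ox E)/(V_{2\la}\ox\Lambda^2E)\;.
\end{equation}
It also follows that $H_2(\fs)=0$ for every $k\ge2$.

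The right side of \eqref{uE} makes sense for any super vector space $E$, and equals $L$ when $E$ is an odd line. It is a sum of Schur functors of $E$. So the internal degree $n$ part of the Chevalley chain complex of $\fs$ is $(\mathcal C_n\ox E^{\ox n})_{\mathfrak S_n}$, where $\mathcal C_n$ is a complex of $\mathfrak S_n$-modules independent of $E$, namely the multilinear part for $E=\CC^n$. We have shown that $H_2(\mathcal C_n)=0$ when $k\ge2$. Taking coinvariants is exact, so $H_2$ vanishes for the odd line as well.
\end{proof}

\section{Syzygies as a kernel and a cokernel}

\subsection{Reduction of the Chevalley complex}
Split $\Lt=\ff\oplus\fm$ into its even and odd parts. Let $\cP=\bigoplus_j\cP^j$, with $\cP^j=S^j\fm^*$, be the polynomial algebra on $\fm$; all duals are graded. The Chevalley complex of $\Lt$ is
$$\bigoplus_{i,j}\Lambda^i\ff^*\ox\cP^j\;,\qquad d=d'+d''\;.$$
Here $d'$, of bidegree $(1,0)$, is the Chevalley differential of $\ff$ with coefficients in $\cP$. The differential $d''$, of bidegree $(-1,2)$, is dual to the bracket $S^2\fm\to\ff$. They anticommute, so $d''$ induces a map
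$$\varphi:H^1(\ff,\cP^j)\longrightarrow(\cP^{j+2})^{\ff}\;,$$
which preserves the internal degree. Up to a nonzero factor, it takes a cocycle $c:\ff\to\cP^j$ to the invariant polynomial $x\mapsto c([x,x])(x)$. Let $R^{\rm odd}$ and $R^{\rm ev}$ be the sums of the $R_{p,n}$ over odd and even $p$.

\begin{theorem}\label{main}
For every highest weight orbit there is a $G$-equivariant exact sequence
$$0\longrightarrow R^{\rm odd}\longrightarrow H^1(\ff,\cP)\xrightarrow{\ \varphi\ }\cP^{\,\ff}\longrightarrow R^{\rm ev}\longrightarrow0\;,$$
in which $\cP^{\,\ff}\to R^{\rm ev}$ is a homomorphism of algebras. More precisely, $R_{p,p+q}$ is the internal degree $p+q$ component of
\begin{align*}
   \ker\bigl(H^1(\ff,\cP^{q-1})\to(\cP^{q+1})^{\ff}\bigr)&\quad\text{for odd }p\,,\\
   \mathrm{coker}\bigl(H^1(\ff,\cP^{q-2})\to(\cP^{q})^{\ff}\bigr)&\quad\text{for even }p\,.
\end{align*}
\end{theorem}

\begin{proof}
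The Chevalley bicomplex is finite dimensional in each internal degree. Taking $d'$-cohomology first, we get a spectral sequence starting from $H^i(\ff,\cP^j)$. By Theorem \ref{free} the algebra $\ff$ is free, so these groups vanish for $i\ge2$. The next differential is $\varphi$. All later ones lower $i$ by at least $2$, and therefore vanish.

An element of $\Lambda^i\ff^*\ox\cP^j$ of internal degree $n$ has $n\equiv j\pmod2$ and cohomological degree $q=i+j$. Thus $p=n-q\equiv i\pmod2$. So only $i=1$ contributes to \eqref{GKR} for odd $p$, and only $i=0$ for even $p$. This gives the two formulas.

Invariant polynomials form a subalgebra of $d$-cocycles, and the map $\cP^{\,\ff}\to R^{\rm ev}$ takes each to its class. It is multiplicative because \eqref{GKR} is.
\end{proof}

\subsection{Property $N_2$}
The degrees in the exact sequence are easy to bound.

\begin{corollary}\label{N2}
If $R_{p,p+q}\ne0$, then $p\ge2q-1$. In particular, every highest weight orbit has property $N_2$, and its syzygies of order $p$ have degree at most $(3p+1)/2$.
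\end{corollary}

\begin{proof}
The space $\ff$ starts in degree $2$ and $\fm$ in degree $3$. So $\cP^q$ vanishes below degree $3q$, and $H^1(\ff,\cP^{q-1})$ vanishes below degree $3q-1$. Hence $p+q\ge3q-1$.
\end{proof}

\begin{example}\label{small}
The inequality is an equality for the syzygy $R_{1,2}$ of a quadric, for $R_{3,5}$ of $\Gr(2,5)$, and for $R_{5,8}$ of the variety of 10-dimensional pure spinors. The last two spaces are nonzero by \cite[2.3]{GKR}. Thus for $q=1,2,3$ the least $p$ occurring among all highest weight orbits is exactly $1,3,5$.
\end{example}

\begin{example}
For a complete intersection of two quadrics, $\ff=L_2$ is abelian of dimension $2$, and $R_{2,4}\ne0$. So Theorems \ref{free} and \ref{main} and Corollary \ref{N2} all fail for general Koszul algebras.
\end{example}

\section{A spectral estimate for Koszul complexes}

\subsection{Garland's inequality}\label{setup}
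In this section the group is any connected reductive group. We give each $V_\mu$ a Hermitian product invariant under a compact form and a unit highest vector $v_\mu$. We embed $V_{\mu+\nu}\subset V_\mu\ox V_\nu$ by $v_{\mu+\nu}=v_\mu\ox v_\nu$. The Cartan multiplication $V_\mu\ox V_\nu\to V_{\mu+\nu}$ is then the orthogonal projection.

Let $\omega$ and $\ka-\omega$ be dominant weights, and put $W=V_\omega$. Denote by $K_p(\omega,\ka)$ the middle homology of the Koszul complex
\begin{equation}\label{three}
   \Lambda^{p+1}W\ox V_{\ka-\omega}\longrightarrow\Lambda^pW\ox V_\ka\longrightarrow\Lambda^{p-1}W\ox V_{\ka+\omega}\;.
\end{equation}
Define an operator $\sigma$ on $W\ox V_\ka\subset W\ox W\ox V_{\ka-\omega}$ by transposing the two factors $W$ and projecting orthogonally back. It is Hermitian and equivariant, and equals $1$ on $V_{\ka+\omega}$. Its eigenvalues on the orthogonal complement of $V_{\ka+\omega}$ will be called \emph{nontrivial}.

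The next lemma is Garland's argument \cite{Ga} in this setting\footnote{compare \cite{PW}, where that argument is applied to complexes of orthogonal frames, and \cite{FH}, where a Laplacian computes the homology of the chessboard complexes that govern two-factor Segre syzygies}.

\begin{lemma}\label{garland}
If $K_p(\omega,\ka)\ne0$, then $p\ge1$ and $\sigma$ has a nontrivial eigenvalue $\ge1/p$.
\end{lemma}

\begin{proof}
Choose a cycle $f\ne0$ orthogonal to all boundaries. View it as a tensor in $W^{\ox(p+1)}\ox V_{\ka-\omega}$, skew in the first $p$ places. Up to a scalar, the first map of \eqref{three} is the orthogonal projection onto $W^{\ox p}\ox V_\ka$. Hence $f$ is orthogonal to $\Lambda^{p+1}W\ox V_{\ka-\omega}$, and its alternation over all $p+1$ places vanishes:
$$f=\sum_{i=1}^p(i,p+1)\,f\;.$$
So $p\ge1$. By skew symmetry all the terms have the same scalar product with $f$, which gives $\|f\|^2=p\,\ip{(1\ox\sigma)f}f$. Since $f$ is a cycle, it is orthogonal to $W^{\ox(p-1)}\ox V_{\ka+\omega}$.
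\end{proof}

\subsection{A formula for the eigenvalues}
Suppose that the Lie algebra is graded as $\fu_-\oplus\fl\oplus\fu_+$, where $\fl\oplus\fu_+$ is a standard parabolic subalgebra with abelian nilradical, and that $\fl$ preserves the line through $v=v_\omega$. Put
$$Y=U(\fl)\,v_\ka\;,\qquad Y'=U(\fl)\,v_{\ka-\omega}\;,$$
so that $Y=v\ox Y'$. To $\xi=\sum u_a\ox y_a\in S^j(\fu_-)\ox Y$ we attach
$$\xi_1=\sum u_av\ox y_a\in W\ox Y\;,\qquad\xi_2=\sum u_ay_a\in V_\ka\;.$$

\begin{lemma}\label{eigen}
Let $V_\nu$ be a component of $W\ox V_\ka$. Suppose that the $\fl$-highest vectors of weight $\nu$ in $W\ox Y$, and those of weight $\nu-\omega$ in $V_\ka$, form spaces of dimension at most one. Let $\xi$ be an $\fl$-highest vector of weight $\nu-\omega$ with $\xi_1\ne0$. Then $\xi_2\ne0$, and $\sigma$ acts on $V_\nu$ as
$$(-1)^j\,\|\xi_1\|^2/\|\xi_2\|^2\;.$$
\end{lemma}

\begin{proof}
A highest vector $w$ of $W\ox V_\ka$ always has a nonzero component in $W\ox v_\ka$. So if $w$ has weight $\nu$, its projection to $W\ox Y$ is a nonzero multiple of $\xi_1$. Thus $V_\nu$ has multiplicity one, and $\sigma w=sw$ for a scalar $s$. Normalize $w$ so that the projection equals $\xi_1$. Let $v\ox\psi$ be the projection of $w$ to $v\ox V_\ka$; the vector $\psi$ is $\fl$-highest.

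Since $w$ is orthogonal to $\fu_-\cdot(W\ox V_\ka)$ and $\fu_-$ is abelian, we have $\ip w{uv\ox y}=(-1)^j\ip w{v\ox uy}$ for $u\in S^j(\fu_-)$. Therefore $\|\xi_1\|^2=(-1)^j\ip\psi{\xi_2}$. So $\xi_2\ne0$, and $\psi=c\,\xi_2$ with $c=(-1)^j\|\xi_1\|^2/\|\xi_2\|^2$.

Write $y_a=v\ox y'_a$ and put $\eta=\sum u_av\ox y_a'$. Then $\|\eta\|=\|\xi_1\|$, and transposing the factors $W$ takes $\xi_1$ to $v\ox\eta$. Moreover, $\eta$ is the projection of $\xi_2\in W\ox V_{\ka-\omega}$ to $W\ox Y'$. Hence
$$s\,\|\xi_1\|^2=\ip{\sigma w}{\xi_1}=\ip w{v\ox\eta}=c\,\ip{\xi_2}\eta=c\,\|\xi_1\|^2\;.\qedhere$$
\end{proof}

\subsection{Grassmannians and spinor varieties}
The norms needed here are of a classical kind\footnote{for $\ka=t\omega$ they are instances of the Faraut--Kor\'anyi formula \cite{FK}, and the product in Proposition \ref{gl} is of Capelli type}, and we compute them directly.

\begin{proposition}\label{gl}
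For $\GL_N$ let $\omega=(1^k)$ with $1\le k<N$, and let $\ka$ be a partition with exactly $k$ nonzero parts. Put $l_i=\ka_i+k-i$. Then every nontrivial eigenvalue of $\sigma$ has the form
$$(-1)^j\,j!\Big/\prod_{i\in I}l_i\;,\qquad I\subset\{1,\dots,k\}\,,\quad j=|I|\ge1\;.$$
\end{proposition}

\begin{proof}
Take $\fl=\gl_k\oplus\gl_{N-k}$. By Pieri's rule, the components of $W\ox V_\ka$ have
$$\nu-\omega=\ka-\sum_{i\in I}\e_i+\e_{k+1}+\dots+\e_{k+j}\;,$$
and $I=\varnothing$ gives $V_{\ka+\omega}$. The $\Lambda^j\CC^{N-k}$-isotypic parts of $W\ox Y$ and of $V_\ka$ are multiplicity free under $\fl$, again by Pieri's rule. So Lemma \ref{eigen} applies.

Let $y=(y_{a_1\dots a_j})\in\Lambda^j(\CC^k)^*\ox Y$ be a $\gl_k$-highest vector of weight $\ka-\sum_I\e_i$, written as a skew tensor. In terms of matrix units, put
$$\xi=\sum_{a_1,\dots,a_j\le k}E_{k+1,a_1}\cdots E_{k+j,a_j}\ox y_{a_1\dots a_j}\;.$$
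Then $\|\xi_1\|^2=j!\,\|y\|^2$, where $\|y\|^2$ is the sum of $\|y_{a_1\dots a_j}\|^2$ over all index sequences.

For $m>k$ let $M_m\subset V_\ka$ be the sum of the weight spaces whose $m$-th coordinate is zero. It is $\gl_k$-stable, and is killed by $E_{mm}$ and by $E_{am}$ for $a\le k$. The $\gl_k$-map $(\CC^k)^*\ox M_m\to V_\ka$, $(z_a)\mapsto\sum E_{ma}z_a$, therefore satisfies
$$\Bigl\|\sum_aE_{ma}z_a\Bigr\|^2=\sum_{a,c}\ip{E_{ca}z_a}{z_c}\;.$$
The operator on the right is minus the Casimir tensor of $\gl_k$ for the trace form. For an irreducible $\gl_k$-submodule of $M_m$ of highest weight $\mu$, it acts on the component $\mu-\e_i$ of the tensor product as $\mu_i+k-i$.

Decompose $y$ orthogonally according to the chain of intermediate $\gl_k$-types from $\ka$ to $\ka-\sum_I\e_i$, and apply this computation for $m=k+j,\dots,k+1$ in turn. Each chain removes one box from each row $i\in I$, and that step contributes the factor $l_i$. Hence $\|\xi_2\|^2=\|y\|^2\prod_Il_i$.
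\end{proof}

\begin{proposition}\label{spin}
For $\mathrm{Spin}(2r)$ let $\omega$ be a half-spin weight and $\ka=t\omega$ with $t\ge1$. Then every nontrivial eigenvalue of $\sigma$ has the form
$$(-1)^j\,\frac{1\cdot3\cdots(2j-1)}{t\,(t+2)\cdots(t+2j-2)}\;,\qquad j\ge1\;.$$
\end{proposition}

\begin{proof}
Take $\fl=\gl_r$ and $W=\bigoplus_j\Lambda^{2j}\CC^r$, with $v=1$ and orthonormal monomials. The algebra $\fu_-=\Lambda^2\CC^r$ acts by exterior multiplication. Here $Y$ is a line, $W$ and $S(\fu_-)$ are multiplicity free under $\fl$, and $V_\ka$ is a quotient of $S(\fu_-)\ox Y$. So Lemma \ref{eigen} applies with $\xi=\mathrm{Pf}\ox v^{\ox t}$, where $\mathrm{Pf}\in S^j(\fu_-)$ is the Pfaffian of the elements $e_a\w e_b$ with $a,b\le2j$.

We have $\mathrm{Pf}\cdot v=(2j-1)!!\;e_1\w\dots\w e_{2j}$. By the expansion of the Pfaffian of a sum, $\mathrm{Pf}\cdot v^{\ox t}$ is a sum over the decompositions of $\{1,\dots,2j\}$ into $t$ labelled subsets of even sizes $2j_1,\dots,2j_t$. The corresponding monomial has coefficient $\pm\prod_s(2j_s-1)!!$. Since
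$$\sum_{i\ge0}\frac{((2i-1)!!)^2}{(2i)!}\,x^i=(1-x)^{-1/2}\;,$$
the number $\|\xi_2\|^2/(2j)!$ is the coefficient of $x^j$ in $(1-x)^{-t/2}$. The case $t=1$ gives $\|\xi_1\|^2$, and the formula follows.
\end{proof}

\subsection{Products}
Now let $(\omega,\ka)$ be a pair of weights for a product of groups, with each factor as in Proposition \ref{gl} or \ref{spin}. Attach to the $i$-th factor a number $b_i$, equal to the last nonzero part $\ka_k$ in the first case and to $t$ in the second.

\begin{corollary}\label{alt}
If $K_p(\omega,\ka)\ne0$, then at least one of the following holds:
\begin{enumerate}
\item[(a)] $p\ge\ka_k(\ka_{k-1}+1)/2$ for some general linear factor with $k\ge2$;
\item[(b)] $p\ge t(t+2)/3$ for some spinor factor;
\item[(c)] $p\ge b_ib_{i'}$ for some $i\ne i'$.
\end{enumerate}
\end{corollary}

\begin{proof}
In Proposition \ref{gl} the $c$-th smallest of the $l_i$ is at least $c$. So in both propositions a nontrivial eigenvalue has absolute value at most $1/b_i\le1$. A positive one has $j\ge2$, and is at most $2/(l_kl_{k-1})$ or $3/(t(t+2))$ respectively.

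The operator $\sigma$ of the product is the tensor product of those of the factors. The eigenvalue given by Lemma \ref{garland} is thus a product of eigenvalues, at least one of them nontrivial. If exactly one is nontrivial, we get (a) or (b). Otherwise we get (c).
\end{proof}

\section{The first syzygy in each row}

\subsection{The bound}
Call $\la$ a \emph{tensor weight} if its restriction to each simple factor $\mathrm{Spin}(N)$, $N\ge7$, is a weight of $\mathrm{SO}(N)$. No condition is imposed on the other factors.

\begin{theorem}\label{quad}
Let $R_{p,p+q}\ne0$ with $q\ge1$. Assume that $G$ has no exceptional factors or that $q\ge150$. Then
$$p\ge\frac{q(q+1)}2\quad\text{if $\la$ is a tensor weight,}\qquad\qquad p\ge\frac{q(q+2)}3\quad\text{for every $\la$.}$$
\end{theorem}

The case $q=1$ is trivial, so we assume $q\ge2$. The proof occupies \ref{change}--\ref{end}. Twisting by the Chevalley involution identifies $A$ with the algebra $A(\la)=\bigoplus_tV_{t\la}$ under Cartan multiplication, and we use this form of it.

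\subsection{Changing the module}\label{change}
For a graded $S(W)$-module $B$ write $K_{p,q}(B)$ for the middle homology of
$$\Lambda^{p+1}W\ox B_{q-1}\longrightarrow\Lambda^pW\ox B_q\longrightarrow\Lambda^{p-1}W\ox B_{q+1}\;.$$
Thus $R_{p,p+q}=K_{p,q}(A)$ for $W=A_1$. Replacing $W$ by a space that maps onto it only tensors the Koszul complex with the exterior algebra of the kernel. So a nonzero $K_{p,q}$ stays nonzero.

\begin{lemma}\label{shift}
Let $\cdots\to F_1\to F_0\to B\to0$ be a complex of graded $S(W)$-modules, exact in all degrees $\ge q-1$. If $K_{p,q}(B)\ne0$, then $K_{p-j,q+j}(F_j)\ne0$ for some $0\le j\le p$.
\end{lemma}

\begin{proof}
Discard the components of degree less than $q-1$, and let $B'$ be the kernel of $F_0\to B$. The sequence $K_{p,q}(F_0)\to K_{p,q}(B)\to K_{p-1,q+1}(B')$ is exact. Use induction on $p$.
\end{proof}

We also need a known consequence of Koszulity (compare \cite{Bl}).

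\begin{lemma}\label{linear}
For dominant weights $\mu,\nu$, the module $B=\bigoplus_{t\ge0}V_{\nu+t\mu}$ has a linear free resolution over $A(\mu)$.
\end{lemma}

\begin{proof}
The algebra $\cA=\bigoplus_{s,t\ge0}V_{s\nu+t\mu}$ is Koszul for the total grading; see \cite{IM}, \cite{Bz}, \cite[Th.\,3.5.3]{BK}. Put $A'=A(\mu)$. Up to a homological shift by one, the part of the bar complex of $\cA$ with $s=1$ computes $\CC\ox^{\mathbf L}_{A'}B\ox^{\mathbf L}_{A'}\CC$. A minimal free resolution of $B$ shows that its homology is $\Tor^{A'}(\CC,\CC)\ox\Tor^{A'}(B,\CC)$. So $\Tor_j^{A'}(B,\CC)_t$ embeds in $\Tor^{\cA}_{j+1}(\CC,\CC)_{(1,t)}$, which vanishes for $t\ne j$.
\end{proof}

\subsection{Reduction to a Segre product}\label{segre}
Write $\la=\la_1+\dots+\la_m$, where each $\la_i$ is a weight of one simple factor and is of one of four kinds:
\begin{enumerate}
\item[(G)] a fundamental weight of $\mathrm{SL}(N)$;
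\item[(I)] the weight $\e_1+\dots+\e_k$ of $\mathrm{SO}(N)$ or $\mathrm{Sp}(N)$ with $2k\le N$, or the weight $\e_1+\dots+\e_{k-1}-\e_k$ of $\mathrm{SO}(2k)$;
\item[(S)] a spin or half-spin weight;
\item[(E)] a fundamental weight of an exceptional group.
\end{enumerate}
If $\la$ is a tensor weight, we choose the decomposition without summands of kind (S). The spinor algebra of $\mathrm{Spin}(2r-1)$ is the half-spinor algebra of $\mathrm{Spin}(2r)$, so in kind (S) we may take $\la_i$ to be a half-spin weight. Let $W_i=\Lambda^k\CC^N$ in kind (I), and $W_i=V_{\la_i}$ otherwise. Put $W=\bigotimes_iW_i$; it maps onto $V_\la$.

We use the method of diagonals \cite{CHTV}. Consider the $\ZZ^m$-graded algebra and module
$$\cA=\bigotimes_iA(\la_i)\;,\qquad\cM=\bigoplus_{t_1,\dots,t_m\ge0}V_{t_1\la_1+\dots+t_m\la_m}\;.$$
Over a single factor $A(\la_i)$, the module $\cM$ is a direct sum of modules as in Lemma \ref{linear}. So $\Tor_j^{A(\la_i)}(\cM,\CC)$ has $i$-th degree $j$. The change of rings spectral sequence then shows that $\Tor_j^{\cA}(\cM,\CC)$ has $i$-th degree at most $j$. Hence the $j$-th term of the minimal free resolution of $\cM$ is a sum of modules $\cA(-a)$ with all $a_i\le j$.

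The components of multidegrees $(t,\dots,t)$ in this resolution form a resolution of $A(\la)$ by $S(W)$-modules. Apply Lemma \ref{shift} to it, and put $t_i=q+j-a_i$. We obtain $p'\le p$ and $t_1,\dots,t_m\ge q$ such that
\begin{equation}\label{B}
   K_{p',0}(B)\ne0\qquad\text{for}\qquad B_s=\bigotimes_iA(\la_i)_{t_i+s}\;.
\end{equation}

\subsection{Resolutions of the factors}\label{factors}
For each $i$ we construct a complex $F^i_\bullet$ of graded $S(W_i)$-modules. In degrees $\ge1$ it resolves a module that has $A(\la_i)$ as a direct summand. We also attach a number $e$, the \emph{excess}, to each summand of each $F^i_j$.

In kinds (G) and (S) take $F_0^i=A(\la_i)$ and no other terms, with $e=0$.

In kind (E) take the minimal free resolution over $S(W_i)$. Its $j$-th term is a sum of modules $S(W_i)(-j-e)$ with $e\ge0$, and $e\le j$ by Corollary \ref{N2}. The sheaves $\cO(t)$ with $t\ge0$ have no higher cohomology on the orbit, so the regularity of $A(\la_i)$ is at most the dimension of the orbit. The largest dimension of $G/P$, for $G$ exceptional and $P$ maximal, is $106$, attained for $E_8$. Thus $e\le\min(j,106)$. We regard the components of these modules as representations of $\GL(W_i)$, so that $k=1$ in Proposition \ref{gl}.

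In kind (I) let $U$ be the tautological subbundle on $\Gr(k,N)$. The isotropic subspaces form the smooth zero scheme $Z$ of a regular section of $\mathcal E^*$, where $\mathcal E=S^2U$ or $\mathcal E=\Lambda^2U$. The module $\bigoplus_tH^0(Z,\cO(t))$ is $A(\la_i)$, except for $\mathrm{SO}(2k)$, where $Z$ has two components and $A(\la_i)$ is a direct summand. Take the sections of the Koszul resolution of $\cO_Z$:
$$F^i_j=\bigoplus_{t\ge1}H^0\bigl(\Gr(k,N),\Lambda^j\mathcal E(t)\bigr)\;.$$
The bundle $\Lambda^j\mathcal E$ is a sum of Schur bundles $S_\tau U$ with $|\tau|=2j$. Looking at its weights, we see that $\tau_1\le\min(j,k)+1$. We have $S_\tau U(t)=S_\ka U^*$ for
$$\ka=(t-\tau_k,\dots,t-\tau_1)\;,$$
and $\ka_k\ge-k\ge-(N-k)$ when $t\ge1$. By Bott's theorem \cite[Ch.\,4]{We}, this bundle has no higher cohomology. Its space of sections is $V_\ka$ if $\ka_k\ge0$, and is zero otherwise. So $F^i_\bullet$ is a resolution in degrees $\ge1$. Multiplication by $W_i$ on the sections of these bundles is equivariant and nonzero, hence proportional to Cartan multiplication. We put $e=\max(0,\tau_1-j)$, so that $e\le\min(j,1)$.

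\subsection{Proof of Theorem \ref{quad}}\label{end}
Shift each $F^i_\bullet$ by $t_i$ and take their degreewise tensor product. Since $t_i-1\ge1$, in degrees $s\ge-1$ it resolves an $S(W)$-module that has the module $B$ of \eqref{B} as a direct summand. By Lemma \ref{shift} there are integers $j_i\ge0$, with sum $j$, and summands of the $F^i_{j_i}$ whose degreewise product has
$$K_{p'-j,\,j}\ne0\;.$$
The middle term of the corresponding complex involves the component of degree $t_i+j$ of the $i$-th summand. Let $e_i$ be the excess of this summand. By \ref{factors}, the component is an irreducible module as in Proposition \ref{gl} or \ref{spin}, with
\begin{equation}\label{bi}
   b_i\ge q+j-j_i-e_i\;,\qquad0\le e_i\le j_i\;.
\end{equation}
Here $e_i\le1<q$ if there are no exceptional factors, and $e_i\le106<q$ otherwise. So all $b_i\ge1$, and up to nonzero scalars our complex has the form \eqref{three}. We apply Corollary \ref{alt} with $p'-j$ in place of $p$.

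\emph{Case} (a). The factor is of kind (G) or (I). If it is of kind (G), or of kind (I) with $\tau_1\le j$, then $\ka_{k-1}\ge\ka_k\ge q$, and $p\ge q(q+1)/2$. Otherwise $\tau_1=j+1$ and $j=j_i\ge1$, so $\tau_2\le2j-\tau_1=j-1$. Then $\ka_k\ge q-1$ and $\ka_{k-1}\ge q+1$, whence
$$p\ge1+\frac{(q-1)(q+2)}2=\frac{q(q+1)}2\;.$$

\emph{Case} (b). Here $t\ge q$, so $p\ge q(q+2)/3$. This case does not occur for a tensor weight.

\emph{Case} (c). Since $j-j_i\ge j_{i'}\ge e_{i'}$, \eqref{bi} gives $b_i\ge q+e_{i'}-e_i$. Likewise $b_{i'}\ge q+e_i-e_{i'}$. Put $h=|e_i-e_{i'}|$; then $h\le j$ and $h<q$. Hence
$$p\ge j+b_ib_{i'}\ge q^2-h(h-1)\;.$$
Without exceptional factors $h\le1$, and $p\ge q^2$. In general $h\le106$, and for $q\ge150$ we have $q(q-1)\ge22350>2\cdot106\cdot105$. In both situations $p\ge q(q+1)/2$.

Since $q(q+1)/2\ge q(q+2)/3$, the theorem is proved.\qed

\subsection{Sharpness}\label{rest}
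Suppose that $X$ has dimension $d$, codimension $c$ and canonical class $\cO_X(-\iota)$. By \cite[Prop.\,2.3.1]{GKR} its last syzygy is $R_{c,c+q}\simeq\CC$, where $q=d+1-\iota$. This gives the following values.
$$\begin{array}{l|c|c|c|c}
X&d&\iota&q&p=c\\\hline
\Gr(2,q+3)&2q+2&q+3&q&q(q+1)/2\\
\Gr^+_{\rm iso}(5,10)&10&8&3&5\\
\Gr^+_{\rm iso}(6,12)&15&10&6&16\\
E_6/P_1\subset\PP_{26}&16&12&5&10\\
E_8/P_8\subset\PP_{247}&57&29&29&190
\end{array}$$
The first line shows that the first bound of Theorem \ref{quad} is optimal for every $q$. In fact it is attained by many orbits.

\begin{corollary}\label{exact}
Assume the hypothesis of Theorem \ref{quad} on $G$ and $q$, and let $\la$ be a tensor weight. Suppose that the Dynkin diagram has a subdiagram of type $A_{q+2}$ on which $\la$ restricts to the second fundamental weight, counted from either end. Then the least $p$ with $R_{p,p+q}\ne0$ is exactly $q(q+1)/2$. This applies to $\Gr(k,N)$ whenever $2\le k\le N-2$ and $1\le q<\max(k,N-k)$.
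\end{corollary}

\begin{proof}
Choose $x\in\fh$ on which the simple roots of the subdiagram vanish and the others are positive. The eigenspaces of $x$ in $V_{t\la}$ with the top eigenvalue $t\la(x)$ form the Pl\"ucker algebra of $\Gr(2,q+3)$. So in internal degree $n$, the eigenspace with eigenvalue $n\la(x)$ in the Koszul complex of $A(\la)$ is the Koszul complex of that grassmannian. It is a direct summand, and therefore $R_{p,p+q}\ne0$ for $p=q(q+1)/2$.
\end{proof}

The two spinor lines of the table attain the second bound of Theorem \ref{quad} and violate the first. So the restriction to tensor weights is needed, at least for small $q$. The two exceptional lines violate both bounds, so the threshold $150$ cannot be replaced by a number less than $30$.

Let $p_{\min}(q)$ be the least $p$ such that $R_{p,p+q}\ne0$ for some highest weight orbit. We have proved that $p_{\min}(q)\ge2q-1$, with equality for $q\le3$, and that
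$$\frac{q(q+2)}3\le p_{\min}(q)\le\frac{q(q+1)}2\qquad\text{for }q\ge150\;.$$
In this range only spinor weights can keep the upper bound from being an equality. Whether they do remains open.

\end{document}
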